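\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\congest}{\ensuremath{\mathsf{CONGEST}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\depth}{\operatorname{depth}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\fX}{\mathcal X}
\newcommand{\fZ}{\mathcal Z}
\newcommand{\fH}{\mathcal H}
\renewcommand{\paragraph}[1]{\vspace{0.15cm}\noindent{\bf #1}:}

\title{Deterministic Distributed and Parallel\\ Spanning Trees of Optimal Stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

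\begin{abstract}
We give a deterministic algorithm that finds a spanning tree of average stretch $O(\log n)$ in a weighted graph. This stretch is optimal. The algorithm takes $\tO(m)$ work and polylogarithmic depth. In \congest{} it takes $\tO(\sqrt n+D)$ rounds, and $\tO(D)$ rounds if the graph is unweighted.

\smallskip
Earlier parallel and distributed constructions of spanning trees, including the randomized ones, lose further logarithmic factors in the stretch. Our main tool is a deterministic strong-diameter clustering that reaches the optimal tradeoff between diameter and cut edges using only approximate distances.
\end{abstract}

\section{Introduction}

Deterministic low-diameter clustering can be done efficiently in distributed networks. This was first shown for weak diameter \cite{RG20} and then for strong diameter \cite{CG21,REGH22,RHG22}. A central reason to insist on strong diameter, pointed out by Rozho\v{n} \textcircled{r} Haeupler \textcircled{r} Grunau \cite{RHG22}, is the construction of \emph{low-stretch spanning trees}. These trees preserve the lengths of edges on average, and they are used in Laplacian solvers, routing and network design.

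Alon, Karp, Peleg and West \cite{AKPW95} showed that average stretch $\Omega(\log n)$ is sometimes unavoidable and conjectured that $O(\log n)$ is always possible. For over a decade the best bound was $O(\log n\log\log n)$ \cite{AN19}. A recent preprint of Hajiaghayi \cite{Haj26} obtains the logarithmic bound. Parallel and distributed constructions \cite{BEGL19,REGH22} have stayed several logarithmic factors away from it.

We close this gap. Optimal stretch can be achieved by a single algorithm that is deterministic, parallel and distributed.

\subsection{Preliminaries: Models, Oracles and Stretch}

The input is a connected graph $G=(V,E)$ with $n\ge2$ nodes, $m$ edges and hop-diameter $D$. Each edge has a \emph{length} $\ell(e)$ and an \emph{importance} $\mu(e)$, both positive integers bounded by $\poly(n)$. We call $G$ unweighted if all lengths are $1$. For $U\subseteq V$, we write $d_U$ for the distance in the induced subgraph $G[U]$. Logarithms have base $2$, and $\tO$ hides $\poly(\log n)$ factors.

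\begin{definition}[Average Stretch]
The stretch of an edge $e=uv$ in a spanning tree $T$ is $d_T(u,v)/\ell(e)$. The average stretch of $T$ is the $\mu$-weighted mean of this quantity over $E$.
\end{definition}

\paragraph{Models}
In \congest{} \cite{Pel00}, the nodes have unique $O(\log n)$-bit identifiers and exchange $O(\log n)$ bits per edge in each synchronous round. For parallel algorithms we measure work and depth on a PRAM.

\paragraph{Oracles}
We use both models only through two operations.
\begin{itemize}
\item The \emph{distance oracle} receives a subgraph $H$, sources $q$ with offsets $o(q)\ge0$, and a precision $\eps\ge1/\poly(\log n)$. It returns a forest in $H$ that is rooted at sources and covers all nodes reachable from a source. Every covered node $v$ satisfies
\[
o(\mathrm{root}(v))+\depth(v)\le(1+\eps)\min_q\big(o(q)+d_H(q,v)\big),
\]
where depth is measured in length. The left side is the \emph{computed distance} of $v$.
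\item The \emph{aggregation oracle} receives a rooted forest in $G$ and a number at each node. Every node learns the sums over its ancestors, over its descendants, and over $V$.
\end{itemize}

\begin{theorem}[\cite{RGHZL22}, see also {\cite[Section 2]{REGH22}}]\label{thm:oracle}
Both oracles have deterministic implementations with $\tO(m)$ work and $\poly(\log n)$ depth, and with $\tO(\sqrt n+D)$ \congest{} rounds.
\end{theorem}

An algorithm is \emph{efficient} if it is deterministic and consists of $\poly(\log n)$ oracle calls and $\poly(\log n)$ rounds of communication between neighbors, each of $\tO(m)$ total work. Numbers are kept to $\poly(\log n)$ bits, and offsets are rounded to multiples of $1/\poly(n)$. We suppress these rounding errors, which are far below all our tolerances.

\subsection{Comparison with Previous Work}

\begin{table}[ht]
\centering\small
\begin{tabular}{||c|c|c|l||}
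\hline
Paper & Stretch & Spanning? & Parallel and distributed algorithm\\
\hline\hline
\cite{AKPW95} & $2^{O(\sqrt{\log n\log\log n})}$ & \checkmark & ---\\ \hline
\cite{EEST08} & $O(\log^2n\log\log n)$ & \checkmark & ---\\ \hline
\cite{ABN08} & $O(\log n\log\log n\,(\log\log\log n)^3)$ & \checkmark & ---\\ \hline
\cite{AN19} & $O(\log n\log\log n)$ & \checkmark & ---\\ \hline
\cite{Haj26} & $O(\log n)$ & \checkmark & ---\\ \hline
\cite{BEGL19} & $O(\log^3n)$ & \checkmark & randomized, exact distances\\ \hline
\cite{REGH22} & $\poly(\log n)$ & \checkmark & deterministic\\ \hline
\cite{KPR25} & $O(\log n)$ & $\times$ & randomized\\ \hline
this paper & $O(\log n)$ & \checkmark & deterministic\\ \hline
\end{tabular}
\caption{Constructions of low-stretch trees. A dash means that we know of no implementation with that stretch, $\tO(m)$ work and polylogarithmic depth.}\label{table}
\end{table}

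The last four rows of Table~\ref{table} matter most here. The existence of spanning trees with logarithmic stretch is due to \cite{Haj26}, although our proof does not use it. The algorithm of \cite{REGH22} has the complexity we want, but not the stretch. Kyng, Probst Gutenberg and Rieder \cite{KPR25} obtain both, but they use randomness, and their trees, like those of \cite{FRT04}, are not subgraphs of $G$. We prove the following.

\begin{theorem}\label{thm:main}
There is a deterministic algorithm that, given $G$ and a node $x$, computes a spanning tree $T$ with average stretch $O(\log n)$ and with $d_T(x,v)=O(d_G(x,v))$ for all $v$. It takes $\tO(m)$ work and $\poly(\log n)$ depth, or $\tO(\sqrt n+D)$ \congest{} rounds. If $G$ is unweighted, it takes $\tO(D)$ \congest{} rounds.
\end{theorem}

As far as we know, this is also the first deterministic \emph{sequential} algorithm with optimal stretch and nearly linear running time. The round bounds are optimal up to logarithmic factors. Any spanning tree of a cycle needs $\Omega(D)$ rounds, and approximate shortest path trees in weighted graphs need $\widetilde\Omega(\sqrt n)$ rounds \cite{DHK12}. We do not optimize constants or the logarithmic factors in the running time, and both are large.

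\paragraph{Comparison of our algorithm with \cite{REGH22,RHG22}}
We follow \cite{REGH22} in using the star decomposition of \cite{EEST08}. It cuts a ball around the root, clusters the outside around terminals next to the ball, and recurses. We change it in three places.

First, the clusterings of \cite{REGH22,RHG22} separate terminals one identifier bit at a time and pay for each bit. We instead give the terminals delays, as in \cite{MPX13}, and find the delays by local search. If many nodes are nearly tied between two terminals, some small perturbation of the delays improves a bounded objective. So a local optimum has few ties.

Second, every level of a star decomposition forces detours on the paths to the root. The usual remedy is to keep clusters narrow, which cuts more edges. We keep them wide and protect the few nodes through which other clusters are attached. Priorities for such nodes appear in \cite{ABN08}, and the highways of \cite{AN19} serve a similar purpose. Our priorities are code lengths obeying Kraft's inequality. When a path is divided among several clusters, its code length is divided as well.

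Third, we charge each level by the average distance to a root, as in \cite{KPR25}, and pay with the decrease of cluster sizes, as in \cite{Sey95,FRT04}. This needs roots near the dense parts of a cluster. Random sampling would find them. We find them by a trial run that cuts edges at twice the rate. Either the trial breaks up the clusters enough to pay for itself, or it leaves a few heavy clusters whose roots are the nodes we were looking for.

\section{Clustering Algorithm}\label{sec:clustering}

Throughout this section, fix a connected set $X$ of at least two nodes, and positive weights $\nu(e)$ on the edges of $G[X]$ that are within a $\poly(n)$ factor of each other. Put $\nu(v)=\sum_{e\ni v}\nu(e)$ and $\nu(U)=\sum_{v\in U}\nu(v)$. The \emph{cost} of a set of edges is the sum of $\nu(e)/\ell(e)$ over the set. All decisions below are made by aggregation over a spanning tree of $G[X]$, so disjoint sets $X$ can be processed simultaneously.

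\begin{definition}[Code Lengths]
A list of \emph{code lengths} is \emph{admissible} if at most one entry is $0$, all others are at least $1$, and the positive entries $L$ satisfy $\sum2^{-L}\le1$. An item of code length $0$ is \emph{privileged}. An item of code length $L>0$ is \emph{ordinary} and has \emph{weight} $2^{-L}$.
\end{definition}

A \emph{terminal} is a triple $(q,c,o)$ consisting of a node $q$, a label $c$ with an $O(\log n)$-bit name, and an offset $o\ge0$.

\begin{theorem}[Clustering Theorem]\label{thm:clustering}
Suppose we are given $U_0\subseteq X$, at most two terminals at each node of $U_0$, at most $n$ labels with admissible code lengths $L_c$, a rate $\beta$ and a tolerance $\eta$. Let
\[
\sigma(v)=\min_{(q,c,o)}\big(o+d_{U_0}(q,v)+L_c/\beta\big).
\]
Assume that $\eta$, $1/\beta$ and all $\sigma(v)$ are at most $R$, where $R/\eta$ and $\beta R$ are at most $\poly(\log n)$. Then we can efficiently compute a rooted spanning forest of $G[U_0]$ and choose a terminal at each root so that the following holds. Give each node $v$ the label of its root's terminal, and let $\val(v)$ be that terminal's offset plus $\depth(v)$. Then
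\begin{enumerate}[noitemsep]
\item $\val(v)\le\sigma(v)+\eta$ for every $v\in U_0$, and
\item the edges of $G[U_0]$ between different labels have cost $O(\beta\,\nu(U_0))$.
\end{enumerate}
\end{theorem}

For example, give each node its own label, with offset $0$ and code length $\log n$. We get clusters of strong diameter $O(\log n/\beta)$ and cost $O(\beta\,\nu(U_0))$. This matches the tradeoff that \cite{MPX13} obtains with randomness and exact distances.

Fix a constant $\lambda>0$ so small that $\kappa=2\log(1/\lambda)+3$ satisfies $50\lambda\le1/(2\kappa)$. The algorithm has $P=O(\log n)$ phases, where $(2\kappa)^{-P}\nu(U_0)<\min_v\nu(v)$. Let $\eta_1=\eta/(2P)$ and $\beta_0=\beta$.

Each phase \emph{fixes} some nodes, which then keep their parent, label and value. Let $U_i$ be the set of unfixed nodes after phase $i$. Its terminals are the original terminals lying in $U_i$, together with a terminal $(v,c,\val(u)+\ell(uv))$ for each edge from a fixed node $u$ of label $c$ to a node $v\in U_i$.

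Phase $i$ has a rate $\beta_i$ and its own admissible code lengths $L_c$. The \emph{delay} of label $c$ is $L_c/\beta_i$. If $U$ is the current unfixed set, the \emph{score} $s_c(v)$ is the delay of $c$ plus the minimum of $o+d_U(q,v)$ over the terminals of $c$. Let $s(v)=\min_cs_c(v)$. Let $\gap(v)\in[0,\infty]$ be the second smallest score minus the smallest.

\paragraph{Construction invariants}
After phase $i$ the following hold.
\begin{enumerate}[label=\Roman*.,noitemsep]
\item Distance Invariant: $\val(v)\le\sigma(v)+2i\eta_1$ for fixed $v$, and $s(v)\le\sigma(v)+2i\eta_1$ for unfixed $v$.
\item Mass Invariant: $\nu(U_i)\le(2\kappa)^{-i}\nu(U_0)$.
\end{enumerate}
Both hold for $i=0$.

\subsection{A Cutting Subroutine}

We need to cut along a level set of a function that is known only approximately. The next lemma is a form of blurry ball growing, which was introduced in \cite{BEL20} and derandomized in \cite{REGH22}.

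\begin{lemma}[Cutting Lemma]\label{lem:cut}
Let $U\subseteq X$, let $F$ be a rooted spanning forest of $G[U]$, and let $\zeta>0$. Suppose that $\psi:U\to\mathbb R$ satisfies $|\psi(u)-\psi(v)|\le2d_U(u,v)+\zeta$ for all $u,v$, and $\psi(u)\ge\psi(v)-\zeta$ whenever $u$ is an ancestor of $v$. Let $I$ be an interval with $\zeta\le|I|\le\zeta\poly(\log n)$. Then we can efficiently find $S\subseteq S'\subseteq U$ such that
\begin{enumerate}[noitemsep]
\item $S$ is closed under taking ancestors and contains every $v$ with $\psi(v)\ge\max I$;
\item $S'$ is spanned by a known forest with root set $S$ and depth at most $\zeta$;
\item $\psi\ge\min I-4\zeta$ on $S'$;
\item the edges between $S'$ and $U\setminus S'$ have cost $O(\nu(U)/|I|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E_\gamma$ be the set of edges $uv$ of $G[U]$ with $\min(\psi(u),\psi(v))<\gamma\le\max(\psi(u),\psi(v))+4\zeta$. As $\gamma$ ranges over a grid of spacing $\zeta$ in $I$, each edge $e$ belongs to $O(1+\ell(e)/\zeta)$ of these sets. So we can choose $\gamma\in I$ with
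\begin{equation}\label{eq:near}
\sum_{e\in E_\gamma}\frac{\nu(e)}{\ell(e)+\zeta}=O\big(\nu(U)/|I|\big).
\end{equation}
Let $S$ consist of the nodes with $\psi\ge\gamma$ and their ancestors. Any $S'$ with property 2 has $\psi\ge\gamma-4\zeta$. This gives property 3 and shows that all edges leaving $S'$ lie in $E_\gamma$.

We grow $S_0=S$ in steps $i=0,\dots,k-1$. Here $\rho_i=\zeta/(M+5)^i$, the number $k$ is the first index with $\rho_k<1$, and $M=O(\log n)$ is at least $k$. In step $i$, compute distances $\delta$ from $S_i$ in $G[U]$ with precision $\eps=1/(4M(M+5))$. The $M$ options for $S_{i+1}$ are the sets $\{\delta\le x_j\}$, where $x_j=j(1+4/M)\rho_{i+1}$ and $0\le j<M$. As $x_j\le\rho_i-\rho_{i+1}$, the steps from $i$ on add depth at most $\rho_i$. So $S'=S_k$ has property 2.

An edge $uv$ of length $\ell$ with $\delta(u)\le\delta(v)$ is \emph{exposed} by option $j$ if $\delta(v)>x_j$ and $\delta(u)\le(1+\eps)(x_j+\rho_{i+1})$. An edge leaving $S'$ must be exposed in every step. An exposed edge has $\delta(u)\le2\rho_i$ and $\delta(v)\le(1+\eps)(\delta(u)+\ell)$. Hence the values $x_j$ that expose it lie in an interval of length at most $(1+1/M)\rho_{i+1}+2\ell$. The fraction of options that expose $e$ is therefore at most
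\[
p_i(e)=\begin{cases}1/M&\text{if }\ell\le\rho_{i+1}/M,\\ \min\{1,(2+2\ell/\rho_{i+1})/M\}&\text{otherwise.}\end{cases}
\]
In step $i$ we take the option that minimizes the sum of $\frac{\nu(e)}{\ell(e)}\prod_{i'>i}p_{i'}(e)$ over the edges of $E_\gamma$ exposed in all of the steps $0,\dots,i$. By averaging, the final cost is at most $\sum_{e\in E_\gamma}\frac{\nu(e)}{\ell(e)}\prod_ip_i(e)$.

If $\ell\le\zeta$, let $i$ be the first index with $\rho_{i+1}<\ell$. Then $p_i\le4\ell/(M\rho_{i+1})$, the preceding factor is at most $4/M$, and all earlier factors equal $1/M$. So the product is at most $16(1+5/M)^{k}\ell/\zeta=O(\ell/\zeta)$. If $\ell>\zeta$, the product is at most $1$. Now \eqref{eq:near} gives property 4.
\end{proof}

\subsection{Outline of One Phase}

Let $U=U_{i-1}$. Phase $i$ has three parts.

\paragraph{Choosing the rate}
If $\beta_{i-1}<\kappa\log n/\eta_1$, we set $\beta_i=\kappa\beta_{i-1}$. Otherwise we set $\beta_i=\beta_{i-1}$ and reset every positive code length to $\log n$. Thus $\beta_iR\le\poly(\log n)$ always. Put
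\[
\Gamma=\lambda/(2\beta_i),\qquad\theta=\min(\eta_1,\lambda^2/\beta_i)/100.
\]
We call the distance oracle with precision $\theta/(4R)$, so values up to $4R$ are overestimated by at most $\theta$. Larger values will not matter.

\paragraph{Choosing the delays}
We replace the code lengths by those of Claim~\ref{claim:gap} below, which are at most $\kappa$ times larger. By the choice of the rate, even multiplying all code lengths by $\kappa$ would leave each delay at most $\eta_1$ above its value in the previous phase. In particular, $s(v)\le2R$ on $U$.

\paragraph{Fixing nodes}
We call the distance oracle in $G[U]$ from all terminals, with the delays added to the offsets, and obtain a forest $F$. Next, for each bit position of the label names, we compute the best score among the labels with a $0$ there and the best among those with a $1$. For exact scores, the smallest absolute difference of such a pair is $\gap(v)$. So we obtain a function $\psi$ with $|\psi(v)-\min(\gap(v),\Gamma)|\le\theta$.

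We apply Lemma~\ref{lem:cut} with $\zeta=3\theta$ and $I=[\Gamma/4,\Gamma/2]$, and we fix $S'$. Nodes of $S$ keep their parents in $F$. Nodes of $S'\setminus S$ take their parents from the lemma. A root of $F$ in $S$ whose terminal comes from a fixed neighbor takes that neighbor as its parent.

\subsection{Analysis}

\begin{claim}[Gap Claim]\label{claim:gap}
We can efficiently find admissible code lengths $L'_c\le\kappa L_c$ under which the nodes with $\gap(v)<\Gamma$ have $\nu$-mass at most $50\lambda\,\nu(U)$.
\end{claim}

\begin{proof}
We may assume that there are ordinary labels. Let $d_c(v)$ be the score of $c$ without its delay. For a probability vector $w$ on the ordinary labels, the \emph{bid} of an ordinary label $c$ at $v$ is $\log w_c-\beta_id_c(v)$. The privileged label $c$ bids $-\beta_id_c(v)$. Let $\Phi(w)$ be the $\nu$-weighted mean over $U$ of the highest bid. A node is \emph{contested} if two ordinary labels bid within $\lambda/2$ of its highest bid.

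Encode the label names by a binary code of length $\poly(\log n)$ and relative distance $1/4$, such as a Reed--Solomon code concatenated with a Hadamard code. Each coordinate gives a sign $\chi_c\in\{\pm1\}$ to every label. We use these sign vectors and their negations. Start from the vector $w^0$ proportional to $2^{-L_c}$, so that $w^0_c\ge2^{-L_c}$. The \emph{move} $\chi$ replaces $w$ by
\[
w'_c=(1-\lambda^2)\frac{w_c2^{\lambda\chi_c}}{Z_\chi}+\lambda^2w^0_c,\qquad\text{where }Z_\chi=\sum_cw_c2^{\lambda\chi_c}.
\]
As long as some move raises the computed value of $\Phi$ by at least $2\lambda^2$, we make such a move. One node of $X$ per label contributes to $Z_\chi$. Once $Z_\chi$ is broadcast, every terminal can update $w_c$ for its own label.

We always have $w\ge\lambda^2w^0$, so all highest bids lie in $[-2\beta_iR,0]$. They are computed with a one-sided error of at most $\lambda^2$. Each move thus truly gains at least $\lambda^2$, and the search ends after $\poly(\log n)$ moves.

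Let $p$ be the $\nu$-fraction of contested nodes at the end. A move changes the bid of an ordinary label $c$ by at least $\lambda\chi_c-\log Z_\chi-2\lambda^2$. Moreover,
\[
Z_\chi Z_{-\chi}\le\Big(\frac{Z_\chi+Z_{-\chi}}2\Big)^2=\cosh^2(\lambda\ln2)\le2^{\lambda^2}.
\]
So, on average over $\chi$ and $-\chi$, the highest bid at any node changes by at least $-3\lambda^2$. Suppose now that the node is contested by two labels with different signs. For each of the two moves we follow the label whose sign is $+1$, and the average change is at least $\lambda/2-3\lambda^2$. The signs differ for at least a quarter of all $\chi$. Hence some move gains at least $p\lambda/8-3\lambda^2$. For $p\ge48\lambda$ we would have made another move, so $p<48\lambda$.

It remains to break ties with the privileged label. Consider $y\in\{1,1+2\lambda,1+4\lambda,\dots\}\cap[1,2]$. Call a node \emph{borderline} for $y$ if its computed best ordinary bid, minus $y$, differs from its computed privileged bid by less than $\lambda$. A node is borderline for at most one $y$. So we can choose $y$ for which the borderline fraction is at most $2\lambda$.

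Set $L'_c=\log(1/w_c)+y$ for the ordinary labels. These code lengths are admissible, and $L'_c\le L_c+2\log(1/\lambda)+2\le\kappa L_c$. Consider a node with gap below $\Gamma$. If its two best labels are both ordinary, it is contested. Otherwise it is borderline.
\end{proof}

\begin{claim}[Fixing Claim]\label{claim:fix}
Phase $i$ preserves Invariants (I) and (II). The edges of $G[U]$ that leave $S'$ or join different labels within $S'$ have cost $O(\beta_i\nu(U))$.
\end{claim}

\begin{proof}
Scores are $1$-Lipschitz with respect to $d_U$, so $\min(\gap,\Gamma)$ is $2$-Lipschitz. Let $u$ be an ancestor of $v$ in $F$, and let $c$ be the label of their root. If $\gap(v)>\theta$, then $c$ is the best label of $v$. We then have $s_c(u)\le s(v)+\theta-d_F(u,v)$, and $s_{c'}(u)\ge s(v)+\gap(v)-d_F(u,v)$ for all $c'\ne c$. So $\gap(u)\ge\gap(v)-\theta$, which also holds trivially if $\gap(v)\le\theta$. This verifies the assumptions of Lemma~\ref{lem:cut}.

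Every node with gap at least $\Gamma$ lies in $S$, so Claim~\ref{claim:gap} gives Invariant (II). Every node of $S'$ has gap at least $\Gamma/4-13\theta\ge\Gamma/8>6\theta$. Hence the nodes of $S$ receive their best label. So do the nodes of $S'\setminus S$, which are attached to $S$ by paths of length at most $3\theta$. An edge joining different labels within $S'$ must therefore have length at least $\Gamma/16$. Together with Lemma~\ref{lem:cut}, this gives the cost bound.

For $v\in S'$, the sum of $\val(v)$ and the delay of its label is at most $s(v)+7\theta\le s(v)+\eta_1$. For $v\notin S'$, take a path that realizes $s(v)$. If it avoids $S'$, it remains available. Otherwise, its last node in $S'$ creates a terminal at the next node of the path, and this terminal gives $v$ a score of at most $s(v)+\eta_1$. The delays grew by at most $\eta_1$ in this phase, so Invariant (I) follows.
\end{proof}

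\begin{proof}[Proof of Theorem~\ref{thm:clustering}]
By Invariant (II), all nodes are fixed after $P$ phases. Invariant (I) gives the first property. Every edge between different labels is counted by Claim~\ref{claim:fix} in the first phase that fixes one of its endpoints. As $\beta_i\le\kappa^i\beta$, the total cost is $O\big(\sum_i\kappa^i(2\kappa)^{-(i-1)}\beta\,\nu(U_0)\big)=O(\beta\,\nu(U_0))$.
\end{proof}

\section{Spanning Tree Algorithm}

Scale the importances so that the node masses $\mu(v)=\sum_{e\ni v}\mu(e)$ sum to $1$. Put $a=10^{-8}$.

A \emph{state} $\fX$ is a partition of $V$ into connected clusters, together with a \emph{scale} $r$. Each cluster $X$ has a root $x$, and we write $t(v)=d_X(x,v)$ for $v\in X$. Each cluster also has a list of \emph{portals}. A portal is a node with a code length, and a node may appear several times in the list.

\paragraph{Construction invariants}
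Every state satisfies the following.
\begin{enumerate}[label=\Alph*.,noitemsep]
\item Radius Invariant: $\sum_v\mu(v)t(v)\le r$, and $t(v)\le r\log n$ for all $v$.
\item Portal Invariant: the code lengths of the portals of each cluster are admissible.
\end{enumerate}
We start with the single cluster $V$, the prescribed root and no portals. The initial scale is the depth of a $2$-approximate shortest path tree.

A \emph{step} splits each cluster into smaller ones, joins these in a tree by \emph{connector} edges, and replaces $r$ by $100ar$. Once $r\log n<1$, all clusters are single nodes and the connectors form a spanning tree $T$. At most $J=O(\log n)$ steps will lead from the initial state to the output. We put $\eps=1/(2J)$.

A step needs advice on where the mass of a cluster is concentrated.

\begin{definition}[Guide]
Consider a refinement of a state's partition, with a center in each part. For a node $v$ in cluster $X$ and part $Z$, let $g(v)$ be its distance in $G[X]$ to the center of $Z$, and let $b(v)=\log(\mu(X)/\mu(Z))$. The refinement is a \emph{$z$-guide} if
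\[
\sum_v\mu(v)g(v)\le a^3r\qquad\text{and}\qquad\sum_v\mu(v)b(v)\le2z.
\]
\end{definition}

\subsection{Outline of One Step}

A step receives a state, a parameter $z\in[1,\log n]$ and a $z$-guide. Its \emph{rate} is $\beta=z/(a^3r)$. We compute $\tilde t$ with $t\le\tilde t\le2t$, and we weight each edge $e=uv$ inside a cluster by
\[
\nu(e)=\mu(e)\big(r+\min(\tilde t(u),\tilde t(v))\big).
\]
By Invariant (A), $\nu(V)\le3r$. We also add $2$ to the code length of every ordinary portal.

The \emph{heights} of a shift $k\in\{0,\dots,1/a-1\}$ are the numbers $ar(1+a^2)^i\le r\log n$ with $i\ge0$ and $i\equiv k\pmod{1/a}$. Consecutive heights have a ratio in $[1+a,1+2a]$. For each shift separately, we perform one \emph{split} per height, from the largest height to the smallest. We keep the shift for which a $2$-approximation of the new value of $\sum_v\mu(v)t(v)$ is smallest.

Let $N=O(\log n)$ bound the number of heights, and put $\xi=\eps a^3r/2$ and $\eta=\xi/(7N)$. We always apply Theorem~\ref{thm:clustering} with tolerance $\eta$ and $R=2r\log n$.

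We now describe the split at height $h$ in a cluster $X$. It \emph{captures} some nodes and forms new clusters from them. Let $X'\ni x$ be the part of $X$ not captured so far, let $t'(v)=d_{X'}(x,v)$, and put $L_h=a\beta h$. Note that $L_h\ge1/a$. What remains of $X'$ after the last split is a cluster of the new state, with root $x$.

\paragraph{(a) Cutting a ball}
Compute a spanning tree $F$ of $G[X']$ rooted at $x$ whose depth $\tau$ satisfies $t'\le\tau\le t'+\eta$. Lemma~\ref{lem:cut}, with $\psi=-\tau$, $\zeta=\eta$ and $I=[-(1+a^2)h,-h]$, gives a set $B$ with
\[
\{\tau\le h\}\subseteq B\subseteq\{\tau\le(1+a^2)h+4\eta\}\qquad\text{and}\qquad d_B(x,v)\le t'(v)+3\eta\ \text{ for }v\in B.
\]
Let $U=X'\setminus B$. The \emph{gate} of $v\in U$ is the last node on the $F$-path from $v$ to $x$ before this path first enters $B$.

\paragraph{(b) Choosing the captured nodes}
There are two kinds of \emph{seeds}. The \emph{portal seeds} are the portals in $U$ of code length at most $L_h$. The \emph{center seeds} are the guide centers $c\in U$ with $b(c)\le L_h$, except that if $L_h\ge\log n$, all nodes of $U$ are center seeds. In either case there are at most $2^{L_h}$ center seeds.

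Apply Theorem~\ref{thm:clustering} to $U$ with rate $1/(ah)$ and two labels. The label \textsf{stay} is privileged and has a terminal of offset $\tau(q)+2ah$ at every gate $q$. The label \textsf{leave} has code length $1$ and a terminal of offset $\tau(q)$ at every gate $q$ of a seed. The captured set $W$ consists of the nodes labeled \textsf{leave}.

\paragraph{(c) Forming clusters}
Apply Theorem~\ref{thm:clustering} to $W$ with rate $\beta$. Each gate $q$ of a seed gets its own label, with one terminal of offset $\tau(q)$ at $q$. These gates lie in $W$ by Claim~\ref{claim:split}. A center seed proposes the code length $L_h+1$, an ordinary portal seed of code length $L$ proposes $L+1$, and a privileged one proposes $0$. Each gate takes the smallest proposal of its seeds. This is admissible, as each kind of seed contributes weight at most $1/2$.

Each resulting tree spans a new cluster $Y$, rooted at a gate $q$. The $F$-parent $y\in B$ of $q$ is the \emph{exit} of $Y$, and the edge $qy$ is a connector.

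\paragraph{(d) Updating portals}
The cluster $Y$ takes over the portals that it contains. Its exit $y$ becomes a new portal of $X'\setminus W$.
\begin{itemize}[noitemsep]
\item If $Y$ contains the privileged portal, the code lengths in $Y$ do not change and $y$ is privileged.
\item Otherwise, let $\omega\ge0$ be the total weight of the portals in $Y$. A heaviest of them, if there is one, becomes privileged. The weights of the others are divided by $\omega$. The exit $y$ gets weight $\omega+2^{-2L_h}$.
\end{itemize}

\subsection{Analysis of One Step}

Let $t''$ be the distance to $x$ in $G[X'\setminus W]$, and let $t_Y$ be the distance to the root in a new cluster $Y$.

\begin{claim}[Split Claim]\label{claim:split}
The split at height $h$ has the following properties.
\begin{enumerate}
\item Suppose a walk in $G[U]$ leads from the gate $q$ of a seed to $v$ and has length at most $\tau(v)-\tau(q)+ah/2$. Then the whole walk lies in $W$.
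\item If $v$ is not captured, then $t''(v)\le t'(v)+5\eta$. If $t'(v)\le h-\eta$, then $v$ is not captured and $t''(v)=t'(v)$.
\item Let $v$ be captured into $Y$ with root $q$ and exit $y$. Then $\tau(q)>h$, $t''(y)\le2h$, and
\[
t''(y)+\ell(qy)\le\tau(q)+3\eta,\qquad\tau(q)+t_Y(v)\le t'(v)+4ah+3\eta.
\]
If $v$ is a portal of code length $L$, we may replace $4ah$ by $4\min(ah,L/\beta)$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $u$ lie on the walk in the first property. Since $\tau(v)\le\tau(u)+d_U(u,v)+\eta$, we have $\tau(q)+d_U(q,u)\le\tau(u)+ah/2+\eta$. So in part (b), $\val(u)\le t'(u)+3ah/2+3\eta$. A node labeled \textsf{stay} has value at least $t'(u)+2ah$. Hence $u\in W$.

Every $v\in U$ can use its own gate, so in part (b) it has $\val(v)\le\tau(v)+2ah+\eta$. If $v$ stays, it therefore has a path in $U\setminus W$ of length at most $\tau(v)-\tau(q)+\eta$ to a gate $q$. The parent $y$ of any gate $q$ satisfies $d_B(x,y)+\ell(qy)\le\tau(q)+3\eta$. This gives $t''(v)\le t'(v)+5\eta$, which also holds on $B$. If $t'(v)\le h-\eta$, a shortest path from $x$ to $v$ lies in $B$. This proves the second property.

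For the third, the bounds on $\tau(q)$ and $t''(y)$ follow from $q\notin B$ and $y\in B$. By part (b), $v$ has a path in $W$ of length at most $\tau(v)-\tau(q')+2ah+\eta$ to the gate $q'$ of a seed. So in part (c),
\[
\sigma(v)\le\tau(v)+2ah+\eta+(L_h+1)/\beta\le\tau(v)+4ah+\eta.
\]
As $\tau(q)+t_Y(v)\le\sigma(v)+\eta$, the stated bound follows.

Now let $v$ be a portal of code length $L$. If $L>L_h$, then $\min(ah,L/\beta)=ah$ and we are done. Otherwise $v$ is a seed, and its $F$-path to its gate lies in $W$ by the first property. This gate has code length at most $2L$, also when $L=0$. Hence $\sigma(v)\le\tau(v)+2L/\beta$.
\end{proof}

Over a whole step, the error terms involving $\eta$ add up to at most $\xi$, and $\xi\le a^2h/2$ for every height $h$. A node at distance at most $ar/2$ from the root is not affected by any split. For a node at a larger distance $t$, we have $\xi\le\eps t$.

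\begin{claim}[Portal Claim]\label{claim:portal}
A step preserves Invariant (B). An exit created at height $h$ has code length at most $2L_h$. If a portal of code length $L$ is captured into $Y$, its new code length and that of the exit of $Y$ sum to at most $L$.
\end{claim}

\begin{proof}
After we add $2$ to the code lengths, the ordinary portals of $X$ have total weight at most $1/4$. As long as this total is at most $1/2$, a split has at most $3\cdot2^{L_h}$ seeds, so it raises the total by at most $3\cdot2^{-L_h}$. The $j$-th smallest height, counted from $j=0$, has $L_h\ge1/a+j$. So all splits together add at most $6\cdot2^{-1/a}\le1/4$. The list of $X'$ thus stays admissible.

A cluster containing the privileged portal inherits part of an admissible list. In any other new cluster, a portal that is not the chosen heaviest one had weight at most $\omega/2$, so its new weight is at most $1/2$. These new weights sum to at most $1$.

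The last two statements are clear if $Y$ contains the privileged portal. Otherwise, the captured portal gets code length at most $L+\log\omega$, and the exit gets at most $\min(2L_h,-\log\omega)$.
\end{proof}

\begin{claim}[Radius Claim]\label{claim:radius}
The new state satisfies Invariant (A) with scale $100ar$.
\end{claim}

\begin{proof}
Let $t_{\rm new}$ be the new root distance. By Claim~\ref{claim:split}, $t_{\rm new}(v)\le2t(v)$ always, and
\begin{equation}\label{eq:capture}
t_{\rm new}(v)\le t(v)-(1-5a)h\qquad\text{if $v$ is captured at height }h.
\end{equation}

We first bound the maximum. Suppose that $t(v)\ge4ar\log n$, and let $h$ be the largest height with $(1+2a^2)h\le t(v)$. Then $h\ge t(v)/(1+3a)$ and $L_h\ge\log n$. If $v$ is still present at height $h$, it lies in $U$, so it is a seed and is captured. By \eqref{eq:capture}, $t_{\rm new}(v)\le8a\,t(v)$. Hence every node has $t_{\rm new}(v)\le8ar\log n$.

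For the average, consider $v$ with $t(v)\ge4ar$. Let $h$ be the largest height that is at most $t(v)$, and let $h^+=(1+a^2)^{1/a}h$. Call $v$ \emph{central} if $(1+5a^2)h\le t(v)\le(1-5a^2)h^+$. If $v$ is not central, the shift contains a number $ar(1+a^2)^i$ between $t(v)/(1+5a^2)$ and $t(v)/(1-5a^2)$. There are at most $12$ such numbers, so $v$ is central for all but a $12a$-fraction of the shifts.

Suppose that $v$ is central, $g(v)\le a^2t(v)$ and $b(v)\le L_h$. Along a shortest path from $v$ to its center $c$, the value of $t$ stays in $[(1+3a^2)h,(1-4a^2)h^+]$. So this path lies in $B$ in all splits above $h$, and it lies in $U$ in the split at $h$. In that split $c$ is a seed, and $\tau(c)\le\tau(v)+g(v)+\eta$. The walk from the gate $q$ of $c$ through $c$ to $v$ has length at most
\[
\tau(v)-\tau(q)+2g(v)+\eta\le\tau(v)-\tau(q)+ah/2.
\]
So $v$ is captured, and \eqref{eq:capture} gives $t_{\rm new}(v)\le7a\,t(v)$.

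In all other cases we use $t_{\rm new}\le2t$. Note that $b(v)>L_h$ implies $t(v)\le2b(v)/(a\beta)$. Altogether,
\[
t_{\rm new}(v)\le7a\,t(v)+8ar+2t(v)\cdot\mathbf 1[v\text{ not central}]+\frac{2g(v)}{a^2}+\frac{4b(v)}{a\beta}.
\]
Averaging over $v$ and over the shifts gives at most $(7+8+24+2+8a)\,ar\le50ar$. The shift that we keep is within a factor $2$ of the best.
\end{proof}

\begin{claim}[Cost Claim]\label{claim:cost}
The edges whose endpoints are separated during a step have cost $O(z)$.
\end{claim}

\begin{proof}
In a cluster $X$, parts (a) and (b) at height $h$ cost $O(\nu(X)/h)$. The heights grow geometrically from at least $ar$, so these costs sum to $O(\nu(X)/r)$. Part (c) costs $O(\beta\,\nu(W))$, and the sets $W$ are disjoint. The total over all clusters is $O(\beta\,\nu(V))=O(z)$.
\end{proof}

\subsection{Finding Guides}

Let $\fH(\fX)=\sum_{X\in\fX}\mu(X)\log(1/\mu(X))$ be the entropy of a state. It lies in $[0,\log n]$ and does not decrease under refinement. If $\fZ$ refines $\fX$, then $\sum_v\mu(v)b(v)=\fH(\fZ)-\fH(\fX)$.

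The procedure $\textsc{Shrink}(\fX,z)$ repeats the following four times and then returns $\fX$.
\begin{enumerate}[noitemsep]
\item If $2z\ge\log n$, let $\fZ$ be the partition into single nodes.
\item Otherwise, compute $\fZ=\textsc{Shrink}(\fX,2z)$ on a copy of $\fX$. If $\fH(\fZ)-\fH(\fX)>2z$, \emph{accept} this trial: stop at once and return $\fZ$.
\item Perform one step on $\fX$ with parameter $z$ and guide $\fZ$, using the roots of $\fZ$ as centers.
\end{enumerate}
The steps, connectors and portals of a trial that is not accepted are discarded. The remaining steps are \emph{kept}.

The main algorithm calls \textsc{Shrink} repeatedly until $r\log n<1$. The first call has $z=1$. If $Z$ is the largest parameter of a step kept by one call, the next call has $z=\max(1,Z/2)$.

\begin{claim}[Guide Claim]\label{claim:guide}
Every step receives a valid guide, and the main algorithm is efficient. It keeps $O(\log n)$ steps, whose parameters sum to $O(\log n)$. The rate grows by a factor of at least $2^{11}$ from each kept step to the next.
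\end{claim}

\begin{proof}
The partition into single nodes is a $z$-guide when $2z\ge\log n$. By induction, every call keeps at least four steps. A trial started at scale $r$ therefore ends at scale at most $(100a)^4r=a^3r$. If it is not accepted, it is a $z$-guide by Invariant (A).

The recursion has depth at most $\log\log n$ and branching at most $4$, so a call performs $O(\log^2n)$ steps. The steps kept by one call have nondecreasing parameters of the form $2^jz$, at most four for each value. Each kept step shrinks the scale by the factor $100a$. So the main algorithm makes $O(\log n)$ calls and keeps $O(\log n)$ steps.

The parameters kept by one call sum to at most $8Z$, where $Z$ is the largest of them. If $Z>z$, a trial with parameter $Z$ was accepted and kept, so the call raises the entropy by more than $Z$. Let $\Delta_i$ be the entropy gain of the $i$-th call of the main algorithm, let $Z_i$ be its largest kept parameter, and put $Z_0=0$. Then
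\[
Z_i\le1+Z_{i-1}/2+\Delta_i.
\]
Since $\sum_i\Delta_i\le\log n$, we get $\sum_iZ_i=O(\log n)$.

Finally, the parameter at most halves between consecutive kept steps. So the rate $z/(a^3r)$ grows by a factor of at least $1/(200a)\ge2^{11}$.
\end{proof}

\subsection{Distances in the Tree}

It remains to show that the detours do not accumulate over the steps.

\begin{claim}[Detour Claim]\label{claim:detour}
Consider a cluster with root $x$ at the start of a kept step of rate $\beta$. Suppose that $j$ kept steps remain, including this one. Then the output tree $T$ has the following properties.
\begin{description}
\item[Portal Property:] Every portal $p$ of code length $L$ satisfies
\[
d_T(x,p)\le(1+\eps)^j\Big(t(p)+36\sqrt{L\,t(p)/(a\beta)}\Big).
\]
\item[Node Property:] Every node $v$ of the cluster satisfies $d_T(x,v)\le84(1+\eps)^j\,t(v)$.
\end{description}
\end{claim}

\begin{proof}
We use induction on $j$. After the last step all clusters are single nodes, so both properties hold with $j=0$ and any rate. By Claim~\ref{claim:guide}, we may thus assume them for the new clusters, with $j-1$ and rate $2^{11}\beta$.

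We first prove a bound that holds at any moment of the step between splits. If $p$ is a portal of $X'$ with current code length $L$ and current root distance $t'$, then
\begin{equation}\label{eq:mid}
d_T(x,p)\le(1+\eps)^j\Big(t'+20\sqrt{Lt'/(a\beta)}\Big).
\end{equation}
Put $p_0=p$. If $p_i$ is captured later in the step, let $p_{i+1}$ be the exit of its cluster. The sequence ends with a portal that is never captured. Let $t_i$ and $L_i$ be the root distance and the code length of $p_i$ in the new state. Claim~\ref{claim:portal} gives $\sum_iL_i\le L$.

Let $\Lambda$ be the sum of all $t_i$ and of the lengths of the connectors between these clusters. The captures happen at distinct heights $h\le2t'$, and no $p_i$ has code length above $L$ when it is captured. So Claim~\ref{claim:split} gives
\[
\Lambda\le(1+\eps)t'+\Delta,\qquad\text{where }\Delta=4\sum_{h\le2t'}\min(ah,L/\beta).
\]
Consecutive heights have ratio at least $1+a$. Hence $\sum_{h\le2t'}h\le2t'(1+a)/a$ and $\sum_{h\le2t'}\sqrt h\le3\sqrt{2t'}/a$. The first bound gives $\Delta\le9t'$, so $\Lambda\le11t'$. The second, together with $\min(ah,L/\beta)\le\sqrt{ahL/\beta}$, gives $\Delta\le17\sqrt{Lt'/(a\beta)}$. By the induction hypothesis and the Cauchy--Schwarz inequality,
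\[
\frac{d_T(x,p)}{(1+\eps)^{j-1}}\le\Lambda+36\sum_i\sqrt{\frac{L_it_i}{2^{11}a\beta}}\le\Lambda+36\sqrt{\frac{L\Lambda}{2^{11}a\beta}}\le(1+\eps)t'+(17+3)\sqrt{\frac{Lt'}{a\beta}}.
\]
This is \eqref{eq:mid}. Adding $2$ at the start of the step at most triples a code length, and $20\sqrt3\le36$. So the portal property follows.

For the node property, suppose first that $v$ is never captured. Then its root distance grows by a factor of at most $1+\eps$, and induction applies.

Suppose that $v$ is captured at height $h$ into $Y$, with root $q$ and exit $y$. Right after this split, $y$ has root distance at most $2h$ and code length at most $2a\beta h$. So \eqref{eq:mid} and Claim~\ref{claim:split} give
\[
d_T(x,q)\le(1+\eps)^j\big(\tau(q)+3\eta+40h\big)\le42(1+\eps)^j\,\tau(q).
\]
Also, $t_Y(v)\le t(v)+\xi+4ah-\tau(q)\le t(v)-\tau(q)/2$. By induction, $d_T(q,v)\le84(1+\eps)^j(t(v)-\tau(q)/2)$. Adding the two bounds proves the node property.
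\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $(1+\eps)^J\le2$. So the node property for the initial cluster gives $d_T(x,v)\le168\,d_G(x,v)$.

The endpoints of each edge $e=uv$ are separated in exactly one kept step. At the start of that step they share a cluster, and therefore
\[
d_T(u,v)\le168\big(t(u)+t(v)\big)\le336\min\big(t(u),t(v)\big)+168\,\ell(e).
\]
With the weights $\nu$ of that step, this gives $\mu(e)\,d_T(u,v)/\ell(e)\le336\,\nu(e)/\ell(e)+168\,\mu(e)$. By Claims~\ref{claim:cost} and~\ref{claim:guide}, the sum over all edges is $O(\log n)$. Since $\sum_e\mu(e)=1/2$, the average stretch is $O(\log n)$.

The algorithm is efficient, so Theorem~\ref{thm:oracle} gives the work, the depth and the bound of $\tO(\sqrt n+D)$ rounds.

If $G$ is unweighted, every scale is at most $2D$. Distances above $O(r\log n)$ never matter and can be treated as infinite, and every forest that we use has depth $O(r\log n)$. We can then answer each distance query exactly in $\tO(D)$ rounds by a breadth first search in which a node of distance $d$, including the offset, announces itself in round $\lfloor d\rfloor$. Aggregations run along the forests themselves or along a breadth first search tree of $G$. So the algorithm takes $\tO(D)$ rounds.
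\end{proof}

\end{document}
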